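\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rb}{\bar\rho}
\newcommand{\ngn}{\mathrm{ng}}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\val}{val}

\title[Ihara's lemma at all non-Eisenstein ideals]{Ihara's lemma for definite Hermitian spaces\\ at all non-Eisenstein ideals}
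\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalised Ihara lemma conjectured by Clozel, Harris and Taylor for the unitary group of any totally definite Hermitian space: at a split place prime to $p$, every irreducible subrepresentation of the non-Eisenstein part of the space of mod $p$ automorphic forms is generic. The rank, the level and the prime $p$ are arbitrary, and the Galois representation is only assumed to be irreducible. More precisely, a non-generic subrepresentation can occur only if two irreducible summands of the Galois representation differ by a power of the cyclotomic character.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper establishes the generalisation of Ihara's lemma proposed by Clozel, Harris and Taylor \cite[Conjecture B]{CHT}, for the unitary groups of totally definite Hermitian spaces of any dimension.

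In dimension two the statement follows from strong approximation. In higher dimension, the results in the literature place conditions on the residual Galois representation beyond irreducibility, either on Frobenius elements or on the image. We need no such condition. We also make no direct use of the geometry of Shimura varieties: the proof varies automorphic forms, and their periods over a smaller unitary group, in families of characteristic $p$.

The main theorem and the plan of its proof are in \S\ref{results}. Some consequences, the limits of the method, and earlier work are discussed in \S\ref{compl}.

\subsection{The results}\label{results}
Let $F$ be a CM field, with maximal totally real subfield $F^+$, complex conjugation $c$ and absolute Galois group $\Gamma_F$. Let $G$ be the unitary group over $F^+$ of a totally definite Hermitian space of dimension $n\geq2$ over $F$, and let $\Af$ be the finite ad\`eles of $F^+$. Fix a prime $p$ and put $k=\overline{\mathbf F}_p$. By a \emph{split place} we mean a finite place $v$ of $F$ with $v\neq v^c$ and $v\nmid p$. The component $G_v$ of $G(\Af)$ below such a place is isomorphic to $\GL_n(F_v)$.

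Let $\cA$ be the space of locally constant functions $G(F^+)\backslash G(\Af)\to k$. Localisation at the maximal ideals of the Hecke algebra gives a $G(\Af)$-stable decomposition $\cA=\bigoplus\cA_{\rb}$, indexed by semisimple representations $\rb\colon\Gamma_F\to\GL_n(k)$ (see \S\ref{forms}). The ideal is called non-Eisenstein when $\rb$ is irreducible.

\begin{theo}\label{main}
Suppose that $\rb$ is irreducible or, more generally, that its restriction to $\Gamma_{F(\zeta_p)}$ is multiplicity-free. Then for every split place $v$, every irreducible $G_v$-subrepresentation of $\cA_{\rb}$ is generic.
\end{theo}

The extension $F(\zeta_p)/F$ is cyclic of degree prime to $p$. By Clifford theory, the hypothesis therefore says that no two of the irreducible summands of $\rb$ differ by a power of the mod $p$ cyclotomic character. The constant functions show that it cannot be dropped.

In \S\ref{local} we collect local results. For a representation $\pi$ of $\GL_n$ with no Whittaker functional, we show that its pairings with a representation of $\GL_{n-1}$ do not survive a generic unramified twist. We also show that the spherical vectors of $\pi$ are killed by an explicit Hecke operator $D$, which is the discriminant of the Hecke polynomial, up to sign, when the residue field has order $1$ modulo $p$.

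In \S\ref{rigid} we consider the largest $G_v$-subrepresentation $\cN_v\subset\cA$ with no Whittaker functional. We prove, with no hypothesis on Galois representations, that
$$\cN_v\ \text{is independent of the split place}\ v$$
(Theorem \ref{indep}). If a form is generic at one place, it has a nonzero period over a unitary group in $n-1$ variables, and this period deforms along arbitrarily long families of anticyclotomic twists. This forces genericity at the other places. It follows that if $\cN_v$ meets $\cA_{\rb}$, then every element of $\rb(\Gamma_{F(\zeta_p)})$ has a repeated eigenvalue.

That conclusion is compatible with the irreducibility of $\rb$, and in \S\ref{deform} we pass to deformations of $\rb$. We add many auxiliary primes to the level. Each contributes a diamond operator, while the number of equations cutting out $\cN_v$ stays fixed. Non-generic forms must then move in large families. On the other hand, a group-theoretic result (Proposition \ref{idem}) shows that in such a family the inertia groups at the auxiliary primes generate elements with distinct eigenvalues. This contradiction proves Theorem \ref{main}.

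\subsection{Complements}\label{compl}

\subsubsection{Weights} Forms with values in a finite-dimensional smooth $k$-representation of a compact open subgroup at $p$ embed in a finite sum of copies of $\cA$, equivariantly for $G_v$ and the Hecke operators. So the theorem holds in every weight.

\subsubsection{Spherical eigenforms} Let $\rb$ be as in the theorem, and let $f\in\cA_{\rb}$ be a nonzero spherical Hecke eigenvector at $v$. By the theorem and \cite[Corollary 1.5]{Moss}, the representation $k[G_v]f$ is the universal unramified module with the eigenvalues of $f$. Thus the translates of $f$ satisfy no relations other than those implied by the Hecke relations.

\subsubsection{An example} Suppose that $p\neq3$, $\zeta_p\in F$, $n=8$, and that the image of $\rb$ is that of the adjoint representation of $\mathrm{SL}_3(\mathbf F_p)$. Then $\rb$ is irreducible, but each element of its image fixes a plane. No Frobenius element has distinct eigenvalues or a cyclic vector, and each has two eigenvalues whose ratio is the order of the residue field. Theorem \ref{main} applies to any such $\rb$, and \S\ref{deform} is needed to reach it.

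\subsubsection{What is not proved} The conjecture is also posed for the unitary groups of non-split central simple algebras, and these are the groups used in the modularity lifting theorems of \cite{CHT}. Our proof needs a rational unitary subgroup in $n-1$ variables, so it does not cover them.

\subsubsection{Related works} Thorne \cite{ThR} and Boyer \cite{Boy1} obtained cases of the conjecture from the cohomology of Shimura varieties. Yang \cite{Yang} proves it for cohomologically generic ideals, when $p$ is banal at $v$, $\rb$ is unramified at $v$ with distinct Frobenius eigenvalues, and $F_v$ is a nontrivial unramified extension of some $\Q_\ell$. Boyer \cite{Boy2} proves a strong form under hypotheses which include the cyclicity of the residual Frobenius, and the form \cite[Conjecture I]{CHT} under Taylor--Wiles hypotheses. Unlike ours, these works allow division algebras.

Several of our tools come from elsewhere. Restriction to a subgroup as a way of prescribing local components goes back to Burger--Sarnak \cite{BS} and Prasad \cite{Pra}. Lemma \ref{torsion} adapts an argument of \cite{JPSS}. Proposition \ref{norm} is a version of the tame norm relation for diagonal cycles \cite{LS,CFL}. The parahoric auxiliary levels are due to Thorne \cite{ThA}. The use of large families in characteristic $p$ to escape a small residual image follows Skinner--Wiles \cite{SW}, and the argument with minuscule weights follows Serre \cite{Ser}.

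\section{Non-generic representations of $\GL_n$}\label{local}

This section is local. We recall the theory of derivatives, and then prove the statements to be used at each of the places that enter the global argument.

Throughout the paper, $\OO$ is the ring of Witt vectors of $k$, and $\Omega$ is an algebraic closure of its fraction field, which we identify with $\mathbf C$. Representations of $\ell$-adic groups are smooth, and over $k$ unless stated otherwise. Induction and Jacquet modules are unnormalised.

\subsection{Derivatives}\label{deriv}
Let $L$ be a finite extension of $\Q_\ell$, where $\ell\neq p$, with ring of integers $\fo$, uniformiser $\varpi$ and residue field of order $q$. Put $G_n=\GL_n(L)$ and $K_n=\GL_n(\fo)$, and embed $G_{n-i}$ in the upper left corner of $G_n$. Let $N_n\subset P_n\subset G_n$ be the upper unipotent and mirabolic subgroups. Fix a character $\psi\colon L\to\OO^\times$ of conductor $\fo$, and extend it to a nondegenerate character of each $N_i$ in the usual way.

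Let $V$ be a representation of $G_n$ over $k$ or $\OO$. Its derivative $V^{(i)}$ is the space of $(N_i,\psi)$-coinvariants of its Jacquet module of type $(n-i,i)$. The functor $V\mapsto V^{(i)}$ is exact, and $V$ is \emph{generic} if $V^{(n)}\neq0$. We shall use the following facts.

\begin{enumerate}
\item The restriction of $V$ to $P_n$ has a functorial filtration with graded pieces $\cInd_{G_{n-i}N_n}^{P_n}V^{(i)}$ for $1\leq i\leq n$. Its first step is $\mathfrak J(V)=\cInd_{N_n}^{P_n}V^{(n)}$, on which the projection $V\to V^{(n)}$ is evaluation at $1$. See \cite[\S5]{BZ}, \cite[III.1]{Vig} and \cite[\S3.1]{EH}.
\item Jacquet modules of admissible $k$-representations are admissible \cite[II.3]{Vig}.
\item Subrepresentations of finitely generated $k$-representations of $G_n$ are finitely generated \cite{Dat}.
\item Let $I\subset K_n$ be the upper Iwahori subgroup and $I^+$ its pro-$\ell$ radical. Then $V^{I^+}\to V_{N_n}$ is injective, over any ring in which $q$ is invertible. Indeed, a vector in the kernel is killed by $[I^+tI^+]$ for a sufficiently dominant diagonal $t$, and this operator is invertible \cite{VigH}.
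\end{enumerate}

We write $V^{\ngn}$ for the sum of the non-generic subrepresentations of $V$. It is itself non-generic.

\begin{lemm}\label{finpres}
Let $U\subset G_n$ be a compact open subgroup. There are $h_1,\dots,h_t\in k[G_n]$ such that, for every $k$-representation $V$,
$$(V^{\ngn})^U=\{x\in V^U: h_1x=\dots=h_tx=0\}.$$
\end{lemm}
\begin{proof}
Let $W=k[G_n/U]$, and let $W_0$ be the subrepresentation generated by $\mathfrak J(W)$. By (1), $W/W_0$ is non-generic, and every map from $W$ to a non-generic representation kills $W_0$. Hence $(V^{\ngn})^U=\mathrm{Hom}_{G_n}(W/W_0,V)$. By (3), $W_0$ is finitely generated.
\end{proof}

\subsection{Two vanishing results}

\begin{lemm}\label{torsion}
Let $\pi$ be an admissible non-generic representation of $G_n$, let $\sigma$ be an admissible representation of $G_{n-1}$, and let $Y\subset\pi\otimes\sigma$ be finite-dimensional. There is a nonzero $\Theta\in k[X]$ with the following property. Let $R$ be a commutative $k$-algebra, let $x\in R^\times$, and let $B\colon\pi\otimes\sigma\to R$ be a $k$-linear map with
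$$B(hy)=x^{\val\det h}B(y)\qquad(h\in G_{n-1}).$$
Then $\Theta(x)B(Y)=0$.
\end{lemm}
\begin{proof}
Every such $B$ factors through the quotient of the $k[X^{\pm1}]$-module $\pi\otimes\sigma\otimes k[X^{\pm1}]$ by the elements $hy\otimes1-y\otimes X^{\val\det h}$. It is enough to show that this quotient is torsion, that is, that $B=0$ when $R=k(X)$ and $x=X$.

Put $R_i=G_{n-i}N_{n-1}$. Since $P_n=N_nG_{n-1}$, the graded pieces of $\pi$ restrict to $G_{n-1}$ as $\cInd_{R_i}^{G_{n-1}}\pi^{(i)}$, and only $i<n$ occurs. If $B\neq0$, Frobenius reciprocity gives, for some $i<n$, a nonzero map $B'\colon\pi^{(i)}\otimes\sigma\to k(X)$ with
$$B'(ry)=\delta(r)X^{\val\det r}B'(y)\qquad(r\in R_i),$$
where $\delta\colon R_i\to k^\times$ is a modulus character. This map factors through the tensor product of $\pi^{(i)}$ with the Jacquet module of $\sigma$ of type $(n-i,i-1)$. By (2), the central element $z=\varpi1_{n-i}$ of $G_{n-i}$ acts locally finitely on that $k$-vector space. But $z$ multiplies $B'$ by $\delta(z)X^{n-i}$, which is transcendental over $k$. So $B'=0$, a contradiction.
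\end{proof}

Let $T_i=[K_n\diag(\varpi1_i,1_{n-i})K_n]$. We factor the Hecke polynomial formally:
$$\sum_{i=0}^n(-1)^iq^{i(i-1)/2}T_iX^{n-i}=\prod_{i=1}^n(X-a_i).$$
A symmetric polynomial in the $a_i$ over $\Z[1/q]$ is then a Hecke operator. On a complex unramified representation with Satake parameters $\alpha_i$, we have $a_i=q^{(n-1)/2}\alpha_i$. Set
$$D=\prod_{i\neq j}(a_i-qa_j).$$

\begin{lemm}\label{disc}
If $V$ is non-generic, then $D$ kills $V^{K_n}$.
\end{lemm}
\begin{proof}
Let $f\in V^{K_n}$. Since $V^{(n)}=0$, we have $\int_{N_0}\psi^{-1}(u)\,uf\,du=0$ for all large compact open subgroups $N_0\subset N_n$. Here $N_n\cap K_n$ has volume $1$.

Let $\bar N$ be the lower unipotent subgroup and $\mathrm{pr}\colon V\to V_{\bar N}$ the projection. Define $\lambda(g)\in\Z^n$ by $g\in\bar N\varpi^{\lambda(g)}K_n$, so that $\mathrm{pr}(gf)=\varpi^{\lambda(g)}\mathrm{pr}(f)$. Then $\mathrm{pr}(f)$ is killed by
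$$C=\int_{N_0}\psi^{-1}(u)\,[\lambda(u)]\,du\in\OO[\Z^n].$$
Also $\mathrm{pr}(Df)=D(\vartheta)\mathrm{pr}(f)$ by the Satake transform, where $a_i$ is replaced by $\vartheta_i=q^{i-1}[\mathbf e_i]$ and $(\mathbf e_i)$ is the standard basis of $\Z^n$.

The value of $C$ at a complex character of $\Z^n$ is the truncation to $N_0$ of the Jacquet integral of a normalised spherical vector. For $N_0$ large, independently of the character, it equals the full Jacquet integral \cite[\S2]{CS}. The Casselman--Shalika formula \cite[Theorem 5.4]{CS} gives
$$C=\prod_{i<j}(1-q^{-1}\vartheta_j/\vartheta_i).$$
This divides $D(\vartheta)$ in $\OO[\Z^n]$, so $\mathrm{pr}(Df)=0$. By (4) for the opposite Borel subgroup, $Df=0$.
\end{proof}

\subsection{A norm relation}\label{normsec}
Let $T'_j$ and $b_j$ be the analogues of $T_i$ and $a_i$ for $G_{n-1}$. The inverse Rankin--Selberg factor
$$E=\prod_{i=1}^n\prod_{j=1}^{n-1}(1-q^{1-n}a_ib_j)$$
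is a polynomial over $\Z[1/q]$ in the $T_i$ and the $T'_j$. Let $E^*$ be obtained from it by replacing $T'_j$ with its adjoint $[K_{n-1}\diag(\varpi^{-1}1_j,1)K_{n-1}]$.

Let $\cU=\OO[G_n/K_n]$, with generator $e=[K_n]$. The $T_i$ act on $\cU$ by $G_n$-endomorphisms, so $E^*$ acts on $\cU^{K_{n-1}}$. Let $K^1\subset K_{n-1}$ be the subgroup where $\det\equiv1\bmod\varpi$.

\begin{prop}\label{norm}
There is $e'\in\cU^{K^1}$ such that $\Tr_{K_{n-1}/K^1}e'=E^*e$.
\end{prop}
\begin{proof}
Let $\xi_1,\xi_0\in\cInd_{N_n}^{P_n}\psi$ be supported on $N_nK^1$ and $N_nK_{n-1}$, with value $1$ on $K^1$ and $K_{n-1}$ respectively. Let $\bar e$ be the image of $e$ in $\cU^{(n)}$, and put $e'=\xi_1\otimes\bar e\in\mathfrak J(\cU)$. Since $N_n\cap K_{n-1}\subset K^1$, its trace is $\xi_0\otimes\bar e$.

We compare this with $E^*e$ over $\mathbf C$. For unitary Satake parameters $\alpha$, let $W_\alpha$ be the spherical Whittaker function with $W_\alpha(1)=1$. It generates an irreducible tempered representation. By the spherical Plancherel theorem, the $G_n$-maps $e\mapsto W_\alpha$ are jointly injective on $\cU$. Moreover, a Whittaker function of an irreducible representation is determined by its restriction to $G_{n-1}$ \cite{JS}. By \S\ref{deriv}(1), the image of $\xi_0\otimes\bar e$ restricts to $\xi_0$. It remains to see that the image of $E^*e$ does too.

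For a spherical $\psi$-Whittaker function $\kappa$ on $G_{n-1}$, let $\Psi(\kappa)$ be its integral over $N_{n-1}\backslash G_{n-1}$ against the normalised spherical $\psi^{-1}$-Whittaker function with parameters $\beta$. We view it as a formal series graded by $\val\det$; for the functions considered here, each graded part is a finite sum. By Shintani's formula \cite{Shn},
$$\Psi(\kappa)=\sum_{\lambda\ \mathrm{dominant}}\kappa(\varpi^\lambda)\,\delta^{-1/2}(\varpi^\lambda)\,s_\lambda(\beta),$$
where $\delta$ is the modulus character of the Borel subgroup and $s_\lambda$ is the Schur function. In particular $\Psi(\kappa)$ determines $\kappa$, and $\Psi(\xi_0)=1$. The same formula and Cauchy's identity give
$$\Psi(W_\alpha|_{G_{n-1}})=\prod_{i,j}(1-q^{-1/2}\alpha_i\beta_j)^{-1},$$
which is the inverse of the value of $E$ at $(\alpha,\beta)$. By adjunction, applying $E^*$ multiplies $\Psi$ by that value. So the restriction of the image of $E^*e$ has $\Psi=1$, as required.
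\end{proof}

\subsection{Parahoric invariants}\label{para}
Suppose now that $q\equiv1\bmod p$. Fix $0<d<n$ and $\alpha\in k^\times$, with a lift $\tilde\alpha\in\OO$. Let $\fp\subset K_n$ be the standard parahoric subgroup of type $(n-d,d)$. Given a $p$-group quotient $\Delta$ of $(\fo/\varpi)^\times$, let $\fp_1$ be the kernel of the map $\fp\to\Delta$ defined by the determinant of the second block. Put
$$U_j=[\fp_1\diag(\varpi1_j,1_{n-j})\fp_1]\quad(0\leq j\leq n-d),\qquad U_\alpha=\sum_{j=0}^{n-d}(-1)^j\tilde\alpha^{\,n-d-j}U_j.$$
By the Iwahori factorisation, the cosets in $U_j$ are represented by the matrices $\left(\begin{smallmatrix}g&b\\0&1_d\end{smallmatrix}\right)$. Here $g$ runs over coset representatives for the operator $T_j$ of $G_{n-d}$, and $b$ runs over $M_{n-d,d}(\fo)/gM_{n-d,d}(\fo)$. The same representatives serve at level $\fp$. Thus $U_j$ restricts to the analogous operator on $\fp$-invariants, and it induces $q^{jd}T_j$ on the Jacquet module of type $(n-d,d)$. It commutes with $\Delta=\fp/\fp_1$, which is represented by diagonal matrices. The \emph{ordinary part} of a finite $\OO$-module with an action of $U_\alpha$ is the largest summand on which $U_\alpha$ is invertible.

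As $q=1$ in $k$, the Iwahori--Matsumoto presentation identifies the Iwahori--Hecke algebra over $k$ with $k[\Z^n\rtimes S_n]$, by $[IxI]\mapsto x$. Let $\theta_1,\dots,\theta_n$ be the elements given by the standard basis of $\Z^n$.

\begin{lemm}\label{ord}
Suppose that $V^I$ is finite-dimensional, and that the joint eigenvalues of $(\theta_1,\dots,\theta_n)$ on it are orderings of one multiset, in which $\alpha$ has multiplicity $d$. Then the projection to the ordinary part of $V^\fp$ maps $V^{K_n}$ isomorphically onto it.
\end{lemm}
\begin{proof}
Let $W=S_{n-d}\times S_d$. The group $S_n$ acts trivially on $V^{K_n}$, and $W$ acts trivially on $V^\fp$. Decompose the relevant double cosets into cells $Ix\fp$, with $x$ of minimal length in $xW$. This shows that the trace $V^\fp\to V^{K_n}$ is $\sum_{s\in S_n/W}s$, and that $U_j$ acts on $V^\fp$ as the $j$-th elementary symmetric function of $\theta_1,\dots,\theta_{n-d}$. So $U_\alpha$ acts as $\prod_{j\leq n-d}(\alpha-\theta_j)$.

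The ordinary projector is therefore the restriction of the projector $\epsilon$ of $V^I$ onto the generalised eigenspaces of the orderings whose last $d$ entries are $\alpha$. The conjugates $s\epsilon s^{-1}$, for $s\in S_n/W$, are orthogonal idempotents with sum $1$. Hence $\Tr(\epsilon f)=f$ for $f\in V^{K_n}$, and $\epsilon\Tr(y)=y$ for $y\in\epsilon V^\fp$.
\end{proof}

\section{Independence of the place}\label{rigid}

We return to the global notation of \S\ref{results}. After recalling the Galois representations attached to automorphic forms, we interpolate periods along anticyclotomic twists and deduce that $\cN_v$ does not depend on $v$.

\subsection{Automorphic forms and Galois representations}\label{forms}
Fix an orthogonal basis of the Hermitian space. It identifies $G_w$ with $\GL_n(F_w)$ for each split place $w$, and we add a subscript $w$ to the notation of \S\ref{local}. Let $\cA_\OO$ and $\cA_\Omega$ be the analogues of $\cA$ with coefficients in $\OO$ and $\Omega$. The latter is a semisimple representation of $G(\Af)$. Frobenius elements are geometric; those at split places are dense in $\Gamma_F$.

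We use the following known result, in ranks $n$ and $n-1$. It combines base change (\cite[Corollaire 5.3]{Lab}, and \cite{Shin} if $F^+=\Q$) with \cite{CH}; see \cite[\S2]{Gue} for the deduction.

\begin{theo}\label{galois}
For every irreducible $\Pi\subset\cA_\Omega$ there is a continuous semisimple $\rho_\Pi\colon\Gamma_F\to\GL_n(\Omega)$ with the following property. At every split place $w$, the restriction of $\rho_\Pi$ to the Weil group has the same semisimplification as the Langlands parameter of $\Pi_w\otimes|\det|^{(1-n)/2}$. It is unramified if $\Pi_w$ is.
\end{theo}

In the unramified case, the characteristic polynomial of Frobenius is the Hecke polynomial. For a compact open subgroup $K$, the module $\cA_\OO^K$ is finite and free, with reduction $\cA^K$. So each system of eigenvalues in $\cA^K$, for the Hecke operators at the split places where $K$ is $\GL_n(\fo_w)$, comes from a semisimple $\rb$ unramified at those places. The generalised eigenspaces do not change if finitely many places are omitted. As $K$ varies, they give the decompositions $\cA=\bigoplus\cA_{\rb}$ and $\cA_\OO=\bigoplus\cA_{\OO,\rb}$.

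Let $\cN_v=\cA^{\ngn}$, formed for the action of $G_v$. It is stable under $G(\Af)$, and it is the sum of its intersections with the $\cA_{\rb}$.

\subsection{Periods}\label{periods}
Let $H\subset G$ be the unitary group of the span of the first $n-1$ basis vectors, and let $\cA_H$ be its space of $k$-valued forms. Let $Z$ be the norm-one torus of $F/F^+$, so that $\det\colon H\to Z$. At a split place $w$, we have $H_w=\GL_{n-1}(F_w)$ and $Z_w=F_w^\times$.

Fix a split place $v$, of residue characteristic $\ell$, and a nonzero $k$-valued Haar measure on $H_v$. Let $J\subset H(\Af^v)$ be a compact open subgroup. For a locally constant, right $J$-invariant function $\Phi$ on $H(F^+)\backslash H(\Af)$ with values in a $k$-vector space, put
$$\int_J\Phi=\mathrm{vol}(U)\sum_{x\in H(F^+)\backslash H(\Af)/JU}\Phi(x),$$
where $U\subset H_v$ is a torsion-free open pro-$\ell$ subgroup fixing $\Phi$.

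The group $JU$ acts freely on $H(F^+)\backslash H(\Af)$, because the stabilisers are finite and embed in $U$. So the integral is independent of $U$, and it is invariant under translation by $H_v$. For the same reason, $\int_{J_1}\Phi=\int_J\Tr_{J/J_1}\Phi$ if $\Phi$ is invariant under an open subgroup $J_1\subset J$. It follows that $[JgJ]$ and $[Jg^{-1}J]$ are adjoint for the pairing $\int_J\Phi_1\Phi_2$.

\subsection{Periods in anticyclotomic families}

\begin{theo}\label{indep}
For any two split places $u$ and $v$, we have $\cN_u=\cN_v$.
\end{theo}

We may assume $u\neq v,v^c$. By symmetry it is enough to show that $\cN_v$ is non-generic as a representation of $G_u$. Suppose on the contrary that $\cN_v\cap\cA_{\rb}$ is generic at $u$ for some $\rb$. We reach a contradiction in four steps.

\subsubsection{A test vector}
A smooth character $\eta\colon Z(F^+)\backslash Z(\Af)\to k^\times$ defines, through $z\mapsto\eta(z/z^c)$ and class field theory, a character $\tilde\eta$ of $\Gamma_F$. The group $\fo_u^\times$ embeds in the profinite group $Z(F^+)\backslash Z(\Af)$, and $u\nmid p$. So we can choose $\eta$ to be nontrivial on any given open subgroup of $\fo_u^\times$. Choose it so that some $\gamma$ in the inertia group at $u$ satisfies
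$$\rb(\gamma)=1,\qquad\tilde\eta(\gamma)\neq1.$$
We also write $\eta$ for the function $\eta\circ\det$ on $H(\Af)$.

By \S\ref{deriv}(1), the restriction of $\cN_v\cap\cA_{\rb}$ to $H_u$ contains $\cInd_{N_{n-1}}^{G_{n-1}}\psi$. The function supported on $N_{n-1}K_{n-1}$ and given there by $xh\mapsto\psi(x)\eta(h)^{-1}$ provides a nonzero $f\in\cN_v\cap\cA_{\rb}$ with
\begin{equation}\label{type}
hf=\eta(h)^{-1}f\qquad(h\in\GL_{n-1}(\fo_u)).
\end{equation}
The vectors of $\cN_v\cap\cA_{\rb}$ satisfying \eqref{type} form a $G(\Af^u)$-stable space. Hence we may take $f$ to be a Hecke eigenvector at almost all split places. By weak approximation, $G(F^+)G(\Af^u)$ is dense in $G(\Af)$. After a translation by $G(\Af^u)$, we may therefore also assume that $f(1)\neq0$.

\subsubsection{A nonzero period}
The function $f|_{H(\Af)}\cdot\eta$ is nonzero. By \eqref{type}, it is invariant under a product subgroup $JU$ as in \S\ref{periods} with $J_u=\GL_{n-1}(\fo_u)$. The pairing on $\cA_H^{JU}$ is perfect. So there is a generalised eigenspace $S_0\subset\cA_H^{JU}$, attached to some $\bar\sigma\colon\Gamma_F\to\GL_{n-1}(k)$, and there is $\varphi$ in the space $S=S_0\cdot\eta$, such that
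\begin{equation}\label{nonzero}
\int_Jf\varphi\neq0.
\end{equation}
The representation $\bar\sigma$ is unramified at $u$, so $\bar\sigma(\gamma)=1$.

The representation $\pi=k[G_v]f$ of $G_v$ is admissible and non-generic, and $\sigma=\cA_H^J\cdot\eta$ is an admissible representation of $H_v$. Let $\Theta\neq0$ be the polynomial given by Lemma \ref{torsion} for $Y=f\otimes S$.

\subsubsection{The twisting place}
Let $Z_0$ be the maximal compact subgroup of $Z(\Af)$. For a split place $w\neq v,v^c$, let $Z_0(w)\subset Z_0$ be the subgroup of elements congruent to $1$ modulo $w$. Let $C_w$ be the maximal $p$-quotient of the finite group $Z(F^+)\backslash Z(\Af)/Z_0(w)$.

\begin{lemm}\label{cheb}
There are infinitely many split places $w$ such that:
\begin{enumerate}
\item[(a)] $q_w\equiv1\bmod p$, $\rb(\mathrm{Frob}_w)=1$, $\bar\sigma(\mathrm{Frob}_w)=1$ and $\eta(\varpi_w)\neq1$;
\item[(b)] the class of $\varpi_v$ in $C_w$ has order greater than $\deg\Theta$.
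\end{enumerate}
\end{lemm}
\begin{proof}
Choose $h\geq1$ and $\varepsilon\in Z(F^+)\subset F^\times$ with $\varpi_v^h\in\varepsilon Z_0$. The group $Z(F^+)\cap Z_0$ is finite, say of order $\mu$. If $\varpi_v^m\in\varepsilon'Z_0(w)$ with $\varepsilon'\in Z(F^+)$, then $\varepsilon'\equiv1\bmod w$ and $\varepsilon^{m\mu}=\varepsilon'^{\,h\mu}$. So the order of $\varepsilon$ modulo $w$ divides $m\mu$. For (b), it thus suffices to make this order divisible by a large power of $p$.

Let $F'$ be the finite Galois extension of $F$ cut out by $\rb$, $\bar\sigma$ and $\tilde\eta$. Let $\kappa\colon\Gamma_{F(\mu_{p^\infty})}\to\Z_p(1)$ be the Kummer homomorphism of $\varepsilon$. The field $F'(\mu_{p^\infty})$ has finite ramification index at $v$, where $\varepsilon$ has nonzero valuation. It therefore does not contain all the $p$-power roots of $\varepsilon$, and $\kappa$ is nonzero on its Galois group.

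As $u\nmid p$, the element $\gamma$ lies in $\Gamma_{F(\mu_{p^\infty})}$. Choose $\gamma'\in\gamma\,\Gamma_{F'(\mu_{p^\infty})}$ with $\kappa(\gamma')\neq0$, say of valuation $a$. For $N>a$, take any $w$ whose Frobenius is conjugate to $\gamma'$ on $F'(\mu_{p^N},\varepsilon^{1/p^N})$. Then (a) holds, and $\varepsilon^{(q_w-1)/p^N}$ has order $p^{N-a}$ modulo $w$. For large $N$ this gives (b).
\end{proof}

\subsubsection{End of the proof}
Take $w$ as in the lemma, such that $f$ is a spherical eigenvector at $w$, the character $\eta$ is unramified at $w$, and $J_w=\GL_{n-1}(\fo_w)$. Substitute the eigenvalues of $f$ for the $T_{i,w}$ in the polynomial $E$ of \S\ref{normsec}. This gives a Hecke operator $E_f$ for $H_w$. By (a), its only eigenvalue on $S$ is $(1-\eta(\varpi_w))^{n(n-1)}\neq0$. So $\varphi=E_f\varphi'$ for some $\varphi'\in S$.

Write the vector of Proposition \ref{norm} as $e'=te$, with $t\in\OO[G_w]$. Let $J_1\subset J$ be obtained by replacing $J_w$ with $K^1$. Apply to $e'$ the $G_w$-map $\cU\to\cA$ sending $e$ to $f$. We find that $tf$ is fixed by $K^1$ and has trace $E_f^*f$. Define
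$$B\colon\pi\otimes\sigma\to k[C_w],\qquad B(y\otimes\phi)=\int_{J_1}(ty)\cdot\phi\cdot[\det],$$
where $[\ \cdot\ ]\colon Z(\Af)\to k[C_w]^\times$ is the tautological character. The integrand is $J_1$-invariant, and $t$ commutes with $G_v$. Hence $B$ has the equivariance of Lemma \ref{torsion}, with $x=[\varpi_v]^{-1}$.

The augmentation of $B(f\otimes\varphi')$ is
$$\int_{J_1}(tf)\,\varphi'=\int_J(E_f^*f)\,\varphi'=\int_Jf\varphi,$$
which is nonzero by \eqref{nonzero}. The ring $k[C_w]$ is local, so $B(f\otimes\varphi')$ is a unit, and Lemma \ref{torsion} gives $\Theta(x)=0$. But $1,x,\dots,x^{\deg\Theta}$ are distinct group elements by (b), hence linearly independent. This contradiction proves Theorem \ref{indep}.\qed

\medskip
From now on we write $\cN$ for $\cN_v$. Lemma \ref{disc} gives the following.

\begin{coro}\label{kills}
For every split place $u$, the operator $D_u$ kills the $\GL_n(\fo_u)$-invariants of $\cN$.
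\end{coro}

\section{Non-generic forms in families}\label{deform}

In this section we prove Theorem \ref{main}. We start with two algebraic statements, and then construct the families to which they are applied. The \emph{discriminant} of an element always means that of its characteristic polynomial.

\subsection{Groups generated by idempotents}

\begin{lemm}\label{proj}
Let $\Gamma\subset\GL_n(k)$ be a finite group for which $k^n$ is semisimple and multiplicity-free. The algebra generated by the projectors onto the eigenspaces of the elements of $\Gamma$ of order prime to $p$ contains a matrix with $n$ distinct eigenvalues.
\end{lemm}
\begin{proof}
Those elements generate a normal subgroup $\Gamma_1$, the quotient $\Gamma/\Gamma_1$ is a $p$-group, and the algebra in question is the span of $\Gamma_1$. By Clifford's theorem $k^n$ is semisimple under $\Gamma_1$. It is enough to show that it is multiplicity-free.

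The $p$-group $\Gamma/\Gamma_1$ acts on $\End_{\Gamma_1}(k^n)=\prod_jM_{m_j}(k)$. Suppose that some $m_j>1$. The stabiliser of that factor acts on it through a unipotent subgroup of $\mathrm{PGL}_{m_j}(k)$, so it fixes a nonzero nilpotent element. The conjugates of this element lie in distinct factors. Their sum is a nonzero nilpotent element of $\End_\Gamma(k^n)$, which is impossible in a product of fields.
\end{proof}

We use determinants in the sense of Chenevier. The $n$-dimensional determinants on a $k$-algebra are represented by a commutative $k$-algebra \cite[Proposition 1.6]{Che}. Over an algebraically closed field, each of them comes from a semisimple representation \cite[Theorem 2.12]{Che}.

Let $\bar e_1,\dots,\bar e_m\in M_n(k)$ be idempotents generating an algebra which contains a matrix with $n$ distinct eigenvalues. Let $\mathscr B$ be the free $k$-algebra on $m$ idempotents $x_1,\dots,x_m$, and let $\bar{\mathrm d}$ be the determinant on $\mathscr B$ given by $x_i\mapsto\bar e_i$.

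\begin{prop}\label{idem}
There is an integer $c_0\geq1$, depending only on $(\bar e_i)$, with the following property. Let $T$ be a commutative local $k$-algebra with residue field $k$, and let $y_1,\dots,y_m$ lie in its maximal ideal. Suppose given a $T$-valued determinant on $\mathscr B$ lifting $\bar{\mathrm d}$, for which every word in the elements $1+y_ix_i$ has discriminant zero. Then $(y_1\cdots y_m)^{c_0}=0$.
\end{prop}
\begin{proof}
There is a universal such $T$. To construct it, adjoin variables $y_i$ to the ring representing determinants, localise at the point $(\bar{\mathrm d},y=0)$, and divide by the discriminants of all the words. It is enough to show that $y_1\cdots y_m$ is nilpotent in this ring. We may therefore assume that $T$ is a domain in which all the $y_i$ are nonzero, and seek a contradiction.

Let $\mathbf K$ be an algebraic closure of the fraction field of $T$. The determinant comes from a semisimple representation of $\mathscr B$ on $V=\mathbf K^n$. Some element of $\mathscr B$ has discriminant in $T^\times$, so $V$ is multiplicity-free.

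Consider the cocharacters $\mu_i(z)=1+(z-1)x_i$ of $\GL(V)$, and the connected algebraic group $\cG$ generated by their images. It spans the image of $\mathscr B\otimes\mathbf K$. Hence $V$ is a faithful, semisimple and multiplicity-free representation of $\cG$, and $\cG$ is reductive.

In a local domain of characteristic $p$, roots of unity inject into the residue field. So $1+y_i$ has infinite order, and the words in the $\mu_i(1+y_i)$ are Zariski dense in $\cG$. Thus the discriminant vanishes on $\cG$. We shall show that, on the contrary, a maximal torus $\mathscr T\subset\cG$ has $n$ distinct weights on $V$.

Let $M$ be the set of cocharacters of $\mathscr T$ that are conjugate in $\cG$ to some $\mu_i$. It is stable under the Weyl group. For each root $\beta$ there is $\mu\in M$ with $\langle\beta,\mu\rangle\neq0$. Otherwise $M$ would be orthogonal to the irreducible component of the root system containing $\beta$. Every $\mu_i$ would then be trivial in the corresponding simple adjoint quotient of $\cG$, although the $\mu_i$ generate $\cG$.

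The weights of such a $\mu$ on $V$ lie in $\{0,1\}$. So for every weight $\lambda$ of $V$,
$$\langle\lambda,\beta^\vee\rangle\,\langle\beta,\mu\rangle=\langle\lambda,\mu\rangle-\langle s_\beta\lambda,\mu\rangle\in\{-1,0,1\}.$$
Hence $|\langle\lambda,\beta^\vee\rangle|\leq1$ for all $\beta$; that is, $\lambda$ is minuscule. In any characteristic, the weights of an irreducible representation with minuscule highest weight form one Weyl orbit and have multiplicity one. The irreducible summands of $V$ have distinct highest weights, so their orbits are disjoint. Thus $\mathscr T$ has $n$ distinct weights, and its generic element has nonzero discriminant.
\end{proof}

\subsection{Auxiliary levels}\label{aux}
Fix $\rb$ as in Theorem \ref{main}, and a split place $v$. The elements of order prime to $p$ in $\rb(\Gamma_{F(\zeta_p)})$ lie in $\rb(\Gamma_{F(\mu_{p^\infty})})$. List the pairs $(\gamma_i,\alpha_i)$, for $1\leq i\leq m$, consisting of a non-scalar such element and one of its eigenvalues. Let $\bar e_i$ be the corresponding projector and $d_i$ its rank. By Lemma \ref{proj}, we have $m\geq1$, and Proposition \ref{idem} applies to $(\bar e_i)$.

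Let $K^v\subset G(\Af^v)$ be a compact open product subgroup with at least one torsion-free component, and put $V_0=\cA_{\rb}^{K^v}$. Let $r,N\geq1$. By Chebotarev's theorem, there is a set of split places
$$Q=\{w_{ij}:1\leq i\leq m,\ 1\leq j\leq r\}$$
with the following properties. They lie over distinct places of $F^+$, away from $v$, at which $K^v$ is $\GL_n(\fo_w)$. For $w=w_{ij}$, we have $q_w\equiv1\bmod p^N$, and a suitable decomposition group contains a Frobenius lift $\phi_w$ with $\rb(\phi_w)=\gamma_i$.

At $w=w_{ij}$ we use the constructions of \S\ref{para}, with $(d,\alpha)=(d_i,\alpha_i)$ and with $\Delta_w$ cyclic of order $p^N$. Let $\Delta_Q=\prod_{w\in Q}\Delta_w$, and let $K^v_1\subset K^v$ be obtained by putting $\fp_{1,w}$ at each $w\in Q$. Let
$$\cM_\OO\subset\cA_{\OO,\rb}^{K_1^v},\qquad\cM\subset\cA_{\rb}^{K_1^v}$$
be the summands that are ordinary at every $w\in Q$. They carry commuting actions of $G_v$, of $\Delta_Q$, and of the Hecke operators at the split places where $K_1^v$ is $\GL_n(\fo_w)$.

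\begin{lemm}\label{free}
We have $\cM^{\Delta_Q}\cong V_0$ as representations of $G_v$. For every compact open $U\subset G_v$, the $k[\Delta_Q]$-module $\cM^U$ is free of rank $\dim V_0^U$.
\end{lemm}
\begin{proof}
Let $w\in Q$, and let $\Pi$ contribute to $\cA_{\OO,\rb}$. We compute on $\Pi_w^I$ through its embedding in the Jacquet module. The joint eigenvalues of the commuting operators $[I\diag(\varpi1_j,1_{n-j})I]$ are of the form $q_w^{-j(j-1)/2}a_1\cdots a_j$. By Theorem \ref{galois}, $(a_1,\dots,a_n)$ is an ordering of the eigenvalues of $\rho_\Pi(\phi_w)$. These operators reduce to $\theta_1\cdots\theta_j$. So the joint eigenvalues of $(\theta_1,\dots,\theta_n)$ on $\cA_{\rb}^{I_w}$ are orderings of the eigenvalues of $\rb(\phi_w)$. The first assertion follows by applying Lemma \ref{ord} at each place of $Q$ in turn.

Since $K^v$ has a torsion-free component, $\Delta_Q$ acts freely on $G(F^+)\backslash G(\Af)/K_1^vU$. Hence $\cM^U$ is a summand of a free module over the local ring $k[\Delta_Q]$. It is free, and its rank is the dimension of its invariants.
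\end{proof}

For $w\in Q$, choose an element $\tau_w$ of the inertia group whose image $\delta_w\in\Delta_w$ under class field theory is a generator. Put $y_w=\delta_w-1\in\OO[\Delta_Q]$.

\begin{prop}\label{monom}
Let $c_1=p^nc_0$, which is independent of $r$, $N$ and $Q$. Let $U\subset G_v$ be compact and open, and for each $i$ let $w_i$ be one of $w_{i1},\dots,w_{ir}$. Then $(y_{w_1}\cdots y_{w_m})^{c_1}$ kills $\cN\cap\cM^U$.
\end{prop}
\begin{proof}
We may assume $\cN\cap\cM^U\neq0$. Let $\TT\subset\End(\cM_\OO^U)$ be the $\OO$-algebra generated by $\Delta_Q$ and the Hecke operators mentioned above. It is finite, flat, reduced and local, with residue field $k$. Let $T$ be its image in $\End(\cN\cap\cM^U)$.

Embed $\TT$ in $\prod_\lambda\Omega$, where $\lambda$ runs over the $\OO$-algebra maps $\TT\to\Omega$. Each $\lambda$ is the eigencharacter of an ordinary vector in some $\Pi$; put $\rho_\lambda=\rho_\Pi$. Let $\rho=\prod_\lambda\rho_\lambda$, and let $R\subset M_n(\prod_\lambda\Omega)$ be the $\TT$-span of $\rho(\Gamma_F)$. By density of Frobenius elements, the characteristic polynomials of the elements of $\rho(\Gamma_F)$ have coefficients in $\TT$. By Amitsur's formula \cite[Corollary 1.14]{Che}, it follows that
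\begin{equation}\label{amitsur}
\det(t_1r_1+\dots+t_lr_l)\in\TT[t_1,\dots,t_l]\qquad(r_1,\dots,r_l\in R).
\end{equation}
Modulo the maximal ideal of $\TT$, the resulting determinant on $\Gamma_F$ is that of $\rb$.

When $q_u\equiv1\bmod p$, the operator $D_u$ is, up to sign and modulo $p$, the discriminant of the Hecke polynomial. By Corollary \ref{kills} and Chebotarev's theorem,
\begin{equation}\label{vanish}
\text{the discriminant of }\rho(g)\text{ is zero in }T\text{ for all }g\in\Gamma_{F(\zeta_p)}.
\end{equation}

We next describe $\rho$ at $w=w_i$. Write $(d,\alpha)=(d_i,\alpha_i)$, and fix $\lambda$ and $\Pi$ as above. The space $\Pi_w^{\fp_1}$ contains a vector on which $\Delta_w$ acts by $\lambda$ and $U_\alpha$ acts by a unit. By \S\ref{deriv}(4), its image in the Jacquet module of type $(n-d,d)$ is nonzero. That module therefore has an irreducible subquotient $\pi_1\otimes\pi_2$ with two properties:
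\begin{itemize}
\item $\pi_1$ is unramified, and no root $b_j$ of its Hecke polynomial reduces to $\alpha$;
\item $\pi_2$ contains the character $\lambda\circ\det$ of $\GL_d(\fo_w)$, so it is a twist of an unramified representation.
\end{itemize}
By Theorem \ref{galois}, the constituents of $\rho_\lambda$ at $w$ are $n-d$ unramified characters, with values $q_w^db_j$ at $\phi_w$, and $d$ characters with value $\lambda(\delta_w)$ at $\tau_w$. Since $\alpha$ has multiplicity $d$ in $\rb(\phi_w)$, the values of the last $d$ characters at $\phi_w$ all reduce to $\alpha$.

The ratio of two characters taken from different groups is residually nontrivial. As $q_w\equiv1\bmod p$, it is neither trivial nor cyclotomic, and its $H^1$ vanishes. So $\rho_\lambda$ splits at $w$ as a direct sum according to the two groups.

By Hensel's lemma, there is a polynomial over $\TT$ whose value $e_i\in R$ at $\rho(\phi_w)$ is the projector onto the eigenvalues lifting $\alpha$. The reduction of this polynomial takes the value $\bar e_i$ at $\gamma_i$. By the splitting just obtained,
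$$\rho(\tau_w)=1+y_we_i+\nu,\qquad\nu e_i=e_i\nu,\qquad\nu^n=0,$$
with $\nu\in R$. Hence
\begin{equation}\label{inertia}
\rho(\tau_w)^{p^n}\equiv1+y_w^{p^n}e_i\pmod{pR}.
\end{equation}

By \eqref{amitsur}, the assignment $x_i\mapsto e_i$ defines a $\TT$-valued determinant on the free $\OO$-algebra on $m$ idempotents. It induces a $T$-valued determinant on $\mathscr B$ lifting $\bar{\mathrm d}$. Again by \eqref{amitsur}, elements of $R$ that are congruent modulo $pR$ have the same characteristic polynomial over $T$. Since the $\tau_{w_i}$ lie in $\Gamma_{F(\zeta_p)}$, \eqref{vanish} and \eqref{inertia} show that every word in the elements $1+y_{w_i}^{p^n}x_i$ has discriminant zero. We conclude by Proposition \ref{idem}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We must show that $\cN\cap\cA_{\rb}=0$. Suppose not, and choose $K^v$ as in \S\ref{aux} and $U\subset G_v$ such that $(V_0^{\ngn})^U\neq0$. Let $h_1,\dots,h_t$ be given by Lemma \ref{finpres}. Choose a compact open $U'\subset G_v$ fixing the images of all the $h_j$ in $k[G_v/U]$. Put
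$$b=t\dim V_0^{U'},\qquad r=b+1,\qquad s=mr.$$
For each $N$, choose $Q$ as in \S\ref{aux} with this value of $r$. Let $A=k[[y_{ij}]]$ be the power series ring in $s$ variables, with maximal ideal $\mathfrak n$. Then $k[\Delta_Q]=A/(y_{ij}^{p^N})$, with $y_{ij}$ mapping to $y_{w_{ij}}$.

The space $X=\cN\cap\cM^U$ is the kernel of
$$(h_1,\dots,h_t)\colon\cM^U\longrightarrow(\cM^{U'})^t.$$
By Lemma \ref{free}, this is a map of free $k[\Delta_Q]$-modules whose target has rank $b$, and it is not injective on $\Delta_Q$-invariants. So its matrix has a kernel modulo $\mathfrak n$. After a change of basis, its first column is represented by elements $g_1,\dots,g_b\in\mathfrak n$.

Let $\mathfrak g$ be the ideal that they generate in $k[\Delta_Q]$. Then $X$ contains a copy of $\mathrm{Ann}(\mathfrak g)$. A group algebra is a Frobenius algebra, so $\mathrm{Ann}(X)\subset\mathrm{Ann}(\mathrm{Ann}(\mathfrak g))=\mathfrak g$. By Proposition \ref{monom}, $X$ is killed by the ideal
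$$\mathfrak a=\prod_{i=1}^m(y_{i1}^{c_1},\dots,y_{ir}^{c_1})\subset A,$$
which does not depend on $N$. Therefore $\mathfrak a\subset(g_1,\dots,g_b)+\mathfrak n^{p^N}$, and
\begin{equation}\label{count}
\dim_kA/\bigl((g_1,\dots,g_b)+\mathfrak n^{p^N}\bigr)\ \leq\ \dim_kA/\bigl(\mathfrak a+\mathfrak n^{p^N}\bigr).
\end{equation}

The ring $A/\mathfrak a$ has dimension $s-r$, so the right-hand side is $O(p^{N(s-r)})$. By Krull's theorem, $A/(g_1,\dots,g_b)$ has dimension at least $s-b$. By Noether normalisation, its associated graded ring contains a polynomial ring on $s-b$ linear forms. Whatever the $g_j$ are, the left-hand side is thus at least
$$\binom{p^N-1+s-b}{s-b}\ \geq\ \frac{p^{N(s-b)}}{(s-b)!}.$$
Since $s-b=s-r+1$, this contradicts \eqref{count} for large $N$.\qed

\begin{thebibliography}{99}

\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Representations of the group $\GL(n,F)$, where $F$ is a non-archimedean local field}, Russian Math. Surveys 31 (1976).

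\bibitem{Boy1} P. Boyer, \emph{Ihara's lemma and level rising in higher dimension}, arXiv:1511.00144.

\bibitem{Boy2} P. Boyer, \emph{Ihara's lemma and integral modularity lifting in higher rank}, arXiv:2304.11351.

\bibitem{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem{CFL} L. Cai, Y. Fan and S. Lai, \emph{Euler systems and relative Satake isomorphism}, arXiv:2410.18392.

\bibitem{CS} W. Casselman and J. Shalika, \emph{The unramified principal series of $p$-adic groups II. The Whittaker function}, Compositio Math. 41 (1980).

\bibitem{Che} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol.~1, London Math. Soc. Lecture Note Ser. 414, 2014.

\bibitem{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

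\bibitem{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{Dat} J.-F. Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).

\bibitem{EH} M. Emerton and D. Helm, \emph{The local Langlands correspondence for $\GL_n$ in families}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{Gue} L. Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).

\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{The Whittaker models of induced representations}, Pacific J. Math. 109 (1983).

\bibitem{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, International Press, 2011.

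\bibitem{LS} S. Lai and C. Skinner, \emph{Anti-cyclotomic Euler system of diagonal cycles}, arXiv:2408.01219.

\bibitem{Moss} G. Moss, \emph{The universal unramified module for $\GL(n)$ and the Ihara conjecture}, Algebra Number Theory 15 (2021); arXiv:1909.02709.

\bibitem{Pra} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).

\bibitem{Ser} J.-P. Serre, \emph{Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque 65 (1979).

\bibitem{Shin} S. W. Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to a paper of W. Goldring, Compos. Math. 150 (2014).

\bibitem{Shn} T. Shintani, \emph{On an explicit formula for class-1 Whittaker functions on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).

\bibitem{SW} C. Skinner and A. Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).

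\bibitem{ThA} J. Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu 11 (2012).

\bibitem{ThR} J. Thorne, \emph{Raising the level for $\GL_n$}, Forum Math. Sigma 2 (2014).

\bibitem{Vig} M.-F. Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. 137, Birkh\"auser, 1996.

\bibitem{VigH} M.-F. Vign\'eras, \emph{The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I}, Compos. Math. 152 (2016).

\bibitem{Yang} X. Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.

\end{thebibliography}

\end{document}
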